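\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\numberwithin{equation}{section}
\newcommand{\M}{\mathcal M}
\newcommand{\Y}{\mathbf Y}
\newcommand{\Esc}{\operatorname{Esc}}
\newcommand{\Stab}{\operatorname{Stab}}

\title{Critical exponents and co-amenability\\ in acylindrically hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider an acylindrically hyperbolic group $\Gamma$ with a proper isometric action on a proper geodesic space. No curvature condition is imposed on this space. We show that every co-amenable subgroup has the same critical exponent as $\Gamma$. When this exponent is finite, the only other subgroups reaching it are those whose growth at infinity is already maximal. Equality of exponents therefore characterizes co-amenability for every strongly positively recurrent action, and in particular for every word metric. The proof rests on a free submonoid of $\Gamma$, finitely many translates of which cover $\Gamma$. It also shows that finitely generated acylindrically hyperbolic groups have purely exponential growth.
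\end{abstract}

\noindent{\footnotesize\textbf{Keywords.} Critical exponents, amenability, acylindrically hyperbolic groups, entropy at infinity, free monoids, purely exponential growth.}

\section{Introduction}

\subsection{Main results}

Throughout the article, $(X,d)$ is a proper geodesic space with a base point $o$, and $\Gamma$ is a group with a proper isometric action on $X$. We write $|\gamma|=d(o,\gamma o)$. A subset $S\subset\Gamma$ has \emph{critical exponent}
\[
h_S=\limsup_{r\to\infty}\frac1r\ln\bigl(1+\#\{\gamma\in S:|\gamma|\le r\}\bigr),
\]
a number which does not depend on $o$. We want to determine the subgroups $\Gamma'<\Gamma$ for which $h_{\Gamma'}=h_\Gamma$.

An action of $\Gamma$ on a set $Q$ is \emph{amenable} if $\ell^2(Q)$ has almost invariant vectors. The subgroup $\Gamma'$ is \emph{co-amenable} if this holds for $Q=\Gamma'\backslash\Gamma$. For a non-empty compact set $K\subset X$, let $\Gamma_K$ consist of those $\gamma$ for which some geodesic from $K$ to $\gamma K$ meets $\Gamma K$ only inside $K\cup\gamma K$. The action on $X$ is \emph{strongly positively recurrent} if $h_{\Gamma_K}<h_\Gamma$ for some $K$. Cocompact actions with $h_\Gamma>0$ are of this kind.

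Coulon, Dougall, Schapira and Tapie \cite{CDST} proved that $h_{\Gamma'}=h_\Gamma$ is equivalent to co-amenability when $X$ is Gromov hyperbolic and the action is strongly positively recurrent. They expected an extension to actions with a contracting element. We prove that the geometry of $X$ plays no role. It is enough for the abstract group $\Gamma$ to be \emph{acylindrically hyperbolic}: it is not virtually cyclic, and it acts with a loxodromic WPD element on some hyperbolic space, which may be unrelated to $X$ \cite{Osin}.

\begin{theo}\label{main}
Let $\Gamma$ be an acylindrically hyperbolic group with a proper isometric action on a proper geodesic space, and let $\Gamma'$ be a subgroup.
\begin{enumerate}
\item If $\Gamma'$ is co-amenable in $\Gamma$, then $h_{\Gamma'}=h_\Gamma$.
\item If the action is strongly positively recurrent, then the converse holds.
\end{enumerate}
\end{theo}

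A group which is not virtually cyclic and acts properly with a contracting element is acylindrically hyperbolic \cite{BBF,Osin}. The expected extension is thus a special case. It covers rank one CAT(0) groups, and mapping class groups acting on Teichm\"uller space (see \cite{ACT} for the recurrence assumption). The theorem also applies to \emph{every} Cayley graph of a finitely generated acylindrically hyperbolic group. For instance, in genus at least two, the Torelli group grows at a strictly smaller exponential rate than the mapping class group, whatever the finite generating set.

The recurrence assumption can be removed as well, once a second cause of equality is taken into account. Let $N_R(\gamma)$ be the maximum, over all geodesics $c$ from $o$ to $\gamma o$, of the number of $g\in\Gamma$ with $d(go,c)\le R$. Set
\[
\Esc(R,\alpha)=\{\gamma\in\Gamma:N_R(\gamma)\le\alpha|\gamma|\},
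\qquad
h^\infty_{\Gamma',\Gamma}=\inf_{R,\alpha>0}h_{\Gamma'\cap\Esc(R,\alpha)}.
\]
The latter quantity is the growth rate of the elements of $\Gamma'$ whose geodesics spend most of their time far from the orbit of the ambient group.

\begin{theo}\label{dichotomy}
Let $\Gamma$ and $\Gamma'$ be as in Theorem~\ref{main}, and assume only that $h_\Gamma<\infty$. Then $h_{\Gamma'}=h_\Gamma$ if and only if $\Gamma'$ is co-amenable in $\Gamma$ or $h^\infty_{\Gamma',\Gamma}=h_\Gamma$.
\end{theo}

The method gives two further results. A group has \emph{Property} (FM) if each of its amenable actions on a countable set has a finite orbit \cite{GM}. Property (T) implies (FM).

\begin{theo}\label{gap}
Assume that $\Gamma$ is acylindrically hyperbolic and that its action is strongly positively recurrent. Then $\sup\{h_{\Gamma'}:[\Gamma:\Gamma']=\infty\}<h_\Gamma$ if and only if $\Gamma$ has Property {\rm(FM)}.
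\end{theo}

In particular $\mathrm{Out}(F_n)$, which has (T) for $n\ge6$ \cite{KKN}, has a growth gap for every finite generating set in that range.

\begin{theo}\label{pure}
If $\Gamma$ is acylindrically hyperbolic and $h_\Gamma<\infty$, there is $C$ such that $\#\{\gamma:|\gamma|\le r\}\le Ce^{h_\Gamma r}$ for all $r\ge0$. For the word metric of any finite generating set, the ball $B_n$ of radius $n$ therefore satisfies
\[
e^{h_\Gamma n}\le\#B_n\le Ce^{h_\Gamma n}.
\]
\end{theo}

\subsection{Historical background}

\paragraph{Hyperbolic spaces.}
The amenability criterion goes back to Grigorchuk \cite{Gri} and Cohen \cite{Coh} for free groups, and to Brooks \cite{Bro} for convex-cocompact Kleinian groups of large exponent. Roblin \cite{Rob} obtained the first part of Theorem~\ref{main} for normal subgroups in CAT($-1$) geometry. The converse was extended in turn by Stadlbauer \cite{Sta}, Dougall--Sharp \cite{DS} and Coulon--Dal'Bo--Sambusetti \cite{CDS}, up to the theorem of \cite{CDST} quoted above. In \cite{CDST} strong positive recurrence is used for both implications when $\Gamma'$ is not normal. That notion comes from \cite{ACT,Yang,ST}.

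The implication from (FM) to a growth gap is proved in \cite{CDST} for hyperbolic $X$. Skenderi and Yehuda \cite{SY} proved the reverse implication for hyperbolic groups. They also showed that for general groups the existence of a gap depends on the generating set.

\paragraph{Beyond hyperbolic spaces.}
When $X$ has a contracting element, Coulon \cite{Cou} extended Roblin's theorem on normal subgroups, and the upper bound in Theorem~\ref{pure} is due to Yang \cite{Yang}. Ding and Yang \cite{DYa,DYb} studied arbitrary word metrics on acylindrically hyperbolic groups. They proved growth tightness, as well as the inequality $h_N+\frac12h_{\Gamma/N}\ge h_\Gamma$ for infinite normal subgroups $N$. This gives the first part of Theorem~\ref{main} when $\Gamma/N$ has subexponential growth.

Purely exponential growth is recorded as unknown in \cite[Section~1.2]{DYb}. It is shown there to imply that the conjugacy growth series is transcendental. Combined with that work, Theorem~\ref{pure} thus establishes this transcendence for all finitely generated acylindrically hyperbolic groups, as conjectured by Antol\'in and Ciobanu \cite{AC}.

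\subsection{Outline of the proofs}

We first build a free monoid $\M\subset\Gamma$ such that $\Gamma=F\M F$ for a finite set $F$. The construction uses the standard paths of Bestvina, Bromberg, Fujiwara and Sisto \cite{BBFS}, and does not involve $X$. Free subsemigroups of nearly maximal exponent are a familiar tool \cite{Yang}. Working in $\M$ costs only a multiplicative constant.

From \cite{CDST} we borrow the twisted Poincar\'e series $A(s)=\sum_\gamma e^{-s|\gamma|}\rho(\gamma)$, where $\rho$ is the representation on $\ell^2(Q)$. Our central estimate states that
\[
\|A(s)\|=o\Bigl(\frac1{s-h_\Gamma}\Bigr)\quad\text{as } s\downarrow h_\Gamma,
\]
whenever the action on $Q$ is not amenable. It is proved with a scalar Patterson--Sullivan measure on the space of words. The triangle inequality gives half of a shadow lemma for this measure, and a counting argument gives the other half at most words. Martingale convergence then takes the place of the ergodicity of the geodesic flow. Expanding the powers of $A(s)$ turns the estimate into an exponential gap for the elements outside $\Esc(R,\alpha)$.

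For the opposite implication, we count non-backtracking paths that remain in a F\o lner set.

\paragraph{Outline of the paper.}
Section~\ref{sec:monoid} constructs $\M$ and proves Theorem~\ref{pure}. Section~\ref{sec:infinity} deals with growth at infinity, and Section~\ref{sec:twisted} with the central estimate. The other theorems are deduced in Section~\ref{sec:groups}. We also show there that the criterion may hold without strong positive recurrence.

\section{A large free submonoid}\label{sec:monoid}

In this section $\Gamma$ is acylindrically hyperbolic.

\subsection{Axes and standard paths}

\paragraph{Projections.}
Let $t$ be a loxodromic WPD element for an action of $\Gamma$ on a hyperbolic space $(Z,d_Z)$. Let $E\ne\Gamma$ be the maximal virtually cyclic subgroup containing $t$. Fix $z\in Z$ and put $L=Ez$. The stabilizer of $L$ is $E$, and $E$ acts on $L$ transitively and metrically properly \cite[Section~6.1]{DGO}. We call the translates of $L$ \emph{axes}, and denote their set by $\Y$.

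Nearest point projections between axes satisfy the axioms of \cite{BBF}; see also \cite[Section~4.5]{DGO}. By \cite[Theorem~4.1 and Lemma~4.13]{BBFS} they can be perturbed as follows. This is the only geometric result that we use without proof.

\begin{theo}[\cite{BBF,BBFS}]
There are $\theta>0$ and non-empty subsets $\pi_Y(U)\subset Y$, defined for distinct axes $Y,U$, such that $\pi_{\gamma Y}(\gamma U)=\gamma\pi_Y(U)$ for all $\gamma\in\Gamma$, and such that $d_Y(U,V)=\operatorname{diam}(\pi_Y(U)\cup\pi_Y(V))$ has the following properties.
\begin{itemize}
\item[\rm(P0)] $d_Y(U,U)\le\theta$.
\item[\rm(P1)] If $d_Y(U,V)>\theta$, then $\pi_U(V)=\pi_U(Y)$.
\item[\rm(P2)] Given $U$ and $V$, only finitely many $Y$ satisfy $d_Y(U,V)>\theta$.
\end{itemize}
\end{theo}

Replacing $t$ by a power, we assume that
\begin{equation}\label{eq:t}
d_Z(z,t^nz)>4\theta\quad\text{for all }n\ne0.
\end{equation}
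We write $E_0$ for the finite set $\{e\in E:d_Z(z,ez)\le\theta\}$.

\paragraph{Standard paths.}
An axis $Y\ne U,V$ \emph{separates} $U$ and $V$ if $d_Y(U,V)>2\theta$. Two distinct axes are \emph{adjacent} if no axis separates them. A sequence $Y_0,\dots,Y_k$ is \emph{taut} if consecutive terms are distinct and each inner term separates its two neighbours. It is a \emph{standard path} if, in addition, consecutive terms are adjacent. The next lemma is essentially contained in \cite{BBFS}.

\begin{lemm}\label{paths}
\begin{enumerate}
\item The terms of a taut sequence are distinct. For $i<j$ they satisfy $\pi_{Y_i}(Y_j)=\pi_{Y_i}(Y_{i+1})$ and $\pi_{Y_j}(Y_i)=\pi_{Y_j}(Y_{j-1})$.
\item Any two axes $U,V$ are joined by a unique standard path. Its inner terms are exactly the axes separating $U$ and $V$.
\end{enumerate}
\end{lemm}

\begin{proof}
We prove (1) by induction on $j-i$. If $j\ge i+2$, the induction hypothesis gives $d_{Y_{i+1}}(Y_i,Y_j)=d_{Y_{i+1}}(Y_i,Y_{i+2})>2\theta$. Hence $Y_i\ne Y_j$ by (P0), and the first equality follows from (P1). The second is symmetric.

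For (2) we may assume $U\neq V$. By (1), the inner terms of a taut sequence from $U$ to $V$ separate $U$ and $V$. By (P2) there is such a sequence of maximal length. If some axis separated two consecutive terms, (P1) would allow us to insert it without losing tautness. This sequence is therefore a standard path.

Now let $Y_0,\dots,Y_k$ be any standard path from $U$ to $V$, and let $W$ be an axis not on it. For $0<i<k$, one of $d_{Y_i}(U,W)$ and $d_{Y_i}(W,V)$ exceeds $\theta$. By (P1), each $\pi_W(Y_i)$ is then equal to $\pi_W(U)$ or to $\pi_W(V)$. Thus $d_W(U,V)=d_W(Y_i,Y_{i+1})\le2\theta$ for some $i$. This identifies the inner terms. Their order is determined too: by (1) and (P0), $Y$ comes before $Y'$ exactly when it separates $U$ and $Y'$.
\end{proof}

The standard paths starting at $L$ make $\Y$ a tree rooted at $L$.

\paragraph{Centred elements.}
An element $c\in\Gamma\setminus E$ is \emph{centred} if $z$ belongs to both $\pi_L(cL)$ and $\pi_L(c^{-1}L)$. The set $\mathcal C$ of centred elements is symmetric. Replacing $c$ by $ece'$, with $e,e'\in E$, translates these two projections by $e$ and $e'^{-1}$ respectively. Hence $\mathcal C$ is non-empty. The following is a variant of Yang's extension lemma \cite{Yang}.

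\begin{lemm}\label{centred}
There is a finite set $F_0\subset\Gamma$ with $\Gamma=F_0\,\mathcal C\,F_0$. In particular $h_{\mathcal C}=h_\Gamma$.
\end{lemm}

\begin{proof}
Fix $u\in\mathcal C$. Since $Eu$ is disjoint from $E$, it suffices to cover $\Gamma\setminus E$. Let $\gamma\notin E$. By \eqref{eq:t} and the triangle inequality, there are $e,e'\in\{1,t\}$ with
\[
d_L(u^{-1}L,e\gamma L)>2\theta\quad\text{and}\quad d_L(\gamma^{-1}L,e'uL)>2\theta.
\]
Put $c=ue\gamma e'u$. The sequence $L,\ uL,\ ue\gamma L,\ cL$ is taut. Lemma~\ref{paths} gives $\pi_L(cL)=\pi_L(uL)$ and $\pi_L(c^{-1}L)=\pi_L(u^{-1}L)$, so $c$ is centred.
\end{proof}

\subsection{Construction of the monoid}

\begin{theo}\label{monoid}
There are a free submonoid $\M\subset\Gamma$ of rank at least two, possibly infinite, and a finite set $F\subset\Gamma$ such that $\Gamma=F\M F$.
\end{theo}

\begin{proof}
For each axis $Y$ adjacent to $L$, choose one element $\sigma$ with $\sigma L=Y$ and $z\in\pi_L(\sigma^{-1}L)$. Call these elements \emph{letters}. A word $\sigma_1\cdots\sigma_k$ defines the sequence $Y_i=\sigma_1\cdots\sigma_iL$. Every sequence of consecutively adjacent axes starting at $L$ comes from exactly one word. The sequence is a standard path if and only if
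\[
d_L(\sigma_i^{-1}L,\sigma_{i+1}L)>2\theta\quad\text{for }0<i<k,
\]
in which case the word is called \emph{admissible}. By Lemma~\ref{paths}, every coset $\gamma E$ is represented by exactly one admissible word. In particular, distinct admissible words are distinct elements of $\Gamma$.

The group $E$ permutes the axes adjacent to $L$ and is transitive on $L$. Hence there are letters $m,m'$ with $tz\in\pi_L(mL)$ and $t^2z\in\pi_L(m'L)$. By \eqref{eq:t} they are distinct, and the words $\sigma m$ and $\sigma m'$ are admissible for every letter $\sigma$. Let $\M$ consist of the empty word and of all admissible words beginning with $m$. It is closed under concatenation. Cutting in front of each occurrence of $m$ shows that it is freely generated by those of its words that contain $m$ exactly once. These include $m$ and $mm'$.

Let $c\in\mathcal C$ and $g=mtc$. By \eqref{eq:t} the sequence $L,mL,gL$ is taut. So $mL$ lies on the standard path from $L$ to $gL$. Being adjacent to $L$, it is the first step of this path. The admissible word $x$ with $xE=gE$ thus belongs to $\M$. Let $\sigma$ be its last letter. Applying Lemma~\ref{paths}(1) to the standard path and to the sequence $L,mL,gL$, we get
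\[
x\pi_L(\sigma^{-1}L)=\pi_{gL}(L)=g\pi_L(c^{-1}L).
\]
This set contains $xz$ and $gz$, so $x^{-1}g\in E_0$. We have shown that $mt\,\mathcal C\subset\M E_0$, and Lemma~\ref{centred} completes the proof.
\end{proof}

From now on we fix two distinct elements $a,b$ of the basis of $\M$, and set $\ell=\max\{|a|,|b|\}$. Their existence shows that $h_\Gamma>0$. We regard $\M$ as a rooted tree for the prefix order on words in its basis.

\subsection{Purely exponential growth}

In a rooted tree, a \emph{branch} at a vertex $v$ is a non-empty set of children of $v$ together with all their descendants.

\begin{lemm}\label{branch}
Let $V$ be a finite set of vertices in a rooted tree, and let two disjoint branches be given at each $v\in V$. Then at least $\#V$ of these $2\#V$ branches are pairwise disjoint.
\end{lemm}

\begin{proof}
If one of the given branches at $v$ meets $V$, pick in it a vertex $w\in V$ closest to the root. Then $v$ is the nearest strict ancestor of $w$ in $V$, so $w$ determines the branch. Hence at least $\#V$ branches avoid $V$. If branches at two distinct vertices intersect, then one of them contains the vertex at which the other is attached. The branches avoiding $V$ are therefore pairwise disjoint.
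\end{proof}

\begin{proof}[Proof of Theorem~\ref{pure}]
Apply Lemma~\ref{branch} to $V=\{x\in\M:|x|\le r\}$ and to the branches $xa\M$ and $xb\M$. We obtain $\#V$ elements of $\M$ of length at most $r+\ell$, none of which is a prefix of another. Their $k$-fold products are pairwise distinct and have length at most $k(r+\ell)$. Letting $k\to\infty$ gives $\#V\le e^{h_\Gamma(r+\ell)}$. The upper bound follows because $\Gamma=F\M F$. For a word metric the sequence $\#B_n$ is submultiplicative, so Fekete's lemma gives the lower bound.
\end{proof}

\section{Growth at infinity}\label{sec:infinity}

Acylindrical hyperbolicity is not needed in this section. For $S\subset\Gamma$ we write $\mathcal P_S(s)=\sum_{\gamma\in S}e^{-s|\gamma|}$, so that $h_S=\inf\{s>0:\mathcal P_S(s)<\infty\}$.

\subsection{Escaping elements}

Estimates of the following type are well known; compare \cite{GST}.

\begin{prop}\label{escape}
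Let $K$ be a compact set containing $o$, with $h_{\Gamma_K}<\infty$. Then $h_\Gamma<\infty$ and $h^\infty_{\Gamma,\Gamma}\le h_{\Gamma_K}$.
\end{prop}

\begin{proof}
Choose $R>0$ with $K\subset B(o,R)$. Let $D$ be the union of $\Gamma_K$ and the finite set $\{g:K\cap gK\ne\emptyset\}$. Let $c\colon[0,|\gamma|]\to X$ be a geodesic from $o$ to $\gamma o$, and put $g_0=1$.

Given $g_i$, let $\tau_i$ be the last time at which $c$ lies in $g_iK$. If $\tau_i<|\gamma|$, let $\tau_i'$ be the infimum of the times $\tau>\tau_i$ with $c(\tau)\in\Gamma K$. Only finitely many translates of $K$ meet $c$. Hence one of them, say $g_{i+1}K$, contains both $c(\tau_i')$ and some $c(\tau)$ with $\tau>\tau_i$. Then
\[
\tau_{i+1}>\tau_i,\qquad g_i^{-1}g_{i+1}\in D,\qquad |g_i^{-1}g_{i+1}|\le\tau_{i+1}-\tau_i+2R.
\]
The $g_i$ are distinct, so the process stops at some $g_{k-1}$ with $k\le N_R(\gamma)$. The element $g_{k-1}^{-1}\gamma$ lies in $D$ and has length at most $R$. Thus $\gamma$ is a product of $k\le N_R(\gamma)$ elements of $D$ whose lengths add up to at most $|\gamma|+2Rk$.

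Let $s>h_{\Gamma_K}$, and choose $\lambda\in(0,1)$ with $\lambda e^{2sR}\mathcal P_D(s)<1$. Then
\[
\sum_{\gamma\in\Gamma}\lambda^{N_R(\gamma)}e^{-s|\gamma|}
\le\sum_{k\ge1}\bigl(\lambda e^{2sR}\mathcal P_D(s)\bigr)^k<\infty.
\]
Therefore $h_{\Esc(R,\alpha)}\le s+\alpha\ln(1/\lambda)$. Letting $\alpha\to0$ and then $s\to h_{\Gamma_K}$ proves the second claim. Properness gives $N_R(\gamma)=O(|\gamma|+1)$, so the same estimate proves the first.
\end{proof}

\subsection{Recurrent elements}

Let $\Gamma$ act on the right on a non-empty set $Q$. Let $\rho$ be the representation on the real Hilbert space $\ell^2(Q)$ given by $[\rho(\gamma)\phi](q)=\phi(q\gamma)$. For $s>h_\Gamma$ the twisted Poincar\'e series
\[
A(s)=\sum_{\gamma\in\Gamma}e^{-s|\gamma|}\rho(\gamma)
\]
converges in norm.

\begin{prop}\label{recurrent}
Assume that $0<h_\Gamma<\infty$ and that $(s-h_\Gamma)\|A(s)\|\to0$ as $s\downarrow h_\Gamma$. Then for all $R,\alpha>0$,
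\[
\sup_{q\in Q}h_{\Stab(q)\setminus\Esc(R,\alpha)}<h_\Gamma.
\]
\end{prop}

\begin{proof}
Let $s>h_\Gamma$ and $\lambda=1/(2\|A(s)\|)$. For every $q\in Q$, the following sum is finite:
\[
\sum_{k\ge0}\lambda^k\langle A(s)^{k+1}\delta_q,\delta_q\rangle
=\sum_{\gamma\in\Stab(q)}\ \sum_{k\ge0}\lambda^k\sum_{g_1,\dots,g_k\in\Gamma}\exp\Bigl(-s\sum_{i=0}^k|g_i^{-1}g_{i+1}|\Bigr).
\]
Here $g_0=1$ and $g_{k+1}=\gamma$.

Fix $\gamma$ and a geodesic realizing $N_R(\gamma)$. Order the $N_R(\gamma)$ corresponding elements $g$ according to the position of a point of the geodesic within distance $R$ of $go$. Each subset $\{g_1,\dots,g_k\}$ of them, listed in this order, satisfies $\sum_i|g_i^{-1}g_{i+1}|\le|\gamma|+2Rk$. Summing over all subsets, we obtain
\[
\sum_{\gamma\in\Stab(q)}e^{-s|\gamma|}\bigl(1+\lambda e^{-2sR}\bigr)^{N_R(\gamma)}<\infty.
\]
The exponent of $\Stab(q)\setminus\Esc(R,\alpha)$ is thus at most
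\[
\max\Bigl\{0,\ s-\alpha\ln\Bigl(1+\frac{e^{-2sR}}{2\|A(s)\|}\Bigr)\Bigr\}.
\]
This bound does not depend on $q$. By assumption, the logarithm divided by $s-h_\Gamma$ tends to infinity as $s\downarrow h_\Gamma$. The bound is therefore less than $h_\Gamma$ for $s$ close enough to $h_\Gamma$.
\end{proof}

\section{The twisted Poincar\'e series near the critical exponent}\label{sec:twisted}

\subsection{Main estimate}

In this section $\Gamma$ is acylindrically hyperbolic and $h=h_\Gamma$ is finite. Let $\mu$ be a finitely supported probability measure on $\Gamma$ and let $\varepsilon>0$. We denote by $\mathcal F(\mu,\varepsilon)$ the set of functions $\varphi\colon\Gamma\to[0,1]$ such that
\[
\sum_w\mu(w)\varphi(xwy)\le\varepsilon\quad\text{for all }x,y\in\Gamma.
\]

\begin{theo}\label{mean}
There is a constant $C$, independent of $\mu$ and $\varepsilon$, such that
\[
\limsup_{s\downarrow h}\ \sup_{\varphi\in\mathcal F(\mu,\varepsilon)}\ (s-h)\sum_{\gamma\in\Gamma}e^{-s|\gamma|}\varphi(\gamma)\le C\varepsilon.
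\]
\end{theo}

Before proving this, we record the consequence that we need.

\begin{coro}\label{small}
If the action of $\Gamma$ on $Q$ is not amenable, then $(s-h)\|A(s)\|\to0$ as $s\downarrow h$.
\end{coro}

\begin{proof}
There are a finite set $S\subset\Gamma$ and $\kappa>0$ such that every unit vector $\phi$ satisfies $\|\rho(g)\phi-\phi\|\ge\kappa$ for some $g\in S$. For this $g$, the parallelogram law gives $\frac12\|\phi+\rho(g)\phi\|\le1-\kappa^2/8$. So the probability measure $\mu_0=\frac1{2\#S}\sum_{g\in S}(\delta_1+\delta_g)$ satisfies $\|\rho(\mu_0)\|<1$.

Given $\varepsilon>0$, some convolution power $\mu$ of $\mu_0$ has $\|\rho(\mu)\|\le\varepsilon$. For non-negative unit vectors $\phi,\psi$, the function $\gamma\mapsto\langle\rho(\gamma)\phi,\psi\rangle$ then belongs to $\mathcal F(\mu,\varepsilon)$. Since $A(s)$ has non-negative entries, its norm is the supremum of $\langle A(s)\phi,\psi\rangle$ over such vectors. Theorem~\ref{mean} gives $\limsup(s-h)\|A(s)\|\le C\varepsilon$, and $\varepsilon$ is arbitrary.
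\end{proof}

\subsection{A Patterson--Sullivan measure on words}

\paragraph{Construction.}
Let $\overline\M$ be the set of finite or infinite words in the basis of $\M$. We write $\xi_k$ for the prefix of $\xi$ made of $k$ basis elements, and $[x]$ for the set of words having $x\in\M$ as a prefix. Sending a word to its set of prefixes identifies $\overline\M$ with a closed subset of $\{0,1\}^\M$. So $\overline\M$ is compact and metrizable, and the cylinders $[x]$ generate its Borel $\sigma$-algebra. Left multiplication by an element of $\M$ is continuous.

Following Patterson, we choose a weak-$*$ accumulation point $\nu$, as $s\downarrow h$, of the probability measures
\[
\nu_s=\frac1{\mathcal P_\M(s)}\sum_{y\in\M}e^{-s|y|}\delta_y.
\]
We allow $\nu$ to charge finite words. The triangle inequality gives $x_*\nu_s\le e^{s|x|}\nu_s$. Hence for every $x\in\M$,
\begin{equation}\label{eq:shadow}
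x_*\nu\le e^{h|x|}\,\nu|_{[x]},\qquad\text{and in particular}\qquad\nu[x]\ge e^{-h|x|}.
\end{equation}

\begin{lemm}\label{martingale}
Let $u\in\M$, and let $f$ be a bounded Borel function on $\overline\M$. For $\nu$-almost every infinite word $\xi$, as $k\to\infty$:
\begin{enumerate}
\item $\nu[\xi_k]/\nu[u\xi_k]$ converges to a limit in $(0,\infty)$;
\item $\nu[\xi_k]^{-1}\int_{[\xi_k]}|f-f(\xi)|\,d\nu$ converges to $0$.
\end{enumerate}
\end{lemm}

\begin{proof}
We use the martingale convergence theorem, for the filtration whose $k$-th term is generated by the cylinders of words with at most $k$ basis elements. Applied to the functions $|f-r|$ with $r$ rational, it gives (2).

Let $D$ be the density of $u_*\nu$ with respect to $\nu$. Then $(u_*\nu)[\eta_k]/\nu[\eta_k]\to D(\eta)$ for $\nu$-almost every infinite word $\eta$, hence also for $u_*\nu$-almost every one. Moreover $0<D<\infty$ holds $u_*\nu$-almost everywhere. Taking $\eta=u\xi$ gives (1).
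\end{proof}

\paragraph{Regular words.}
For $x\in\M$, let $x^*$ be whichever of $xa$ and $xb$ has the cylinder of smaller measure, with $x^*=xa$ in case of a tie. Then
\begin{equation}\label{eq:light}
e^{-h\ell}e^{-h|x|}\le\nu[x^*]\le\tfrac12\nu[x].
\end{equation}
Given $\Lambda>0$, we say that $x$ is \emph{$\Lambda$-regular} if $\nu[x^*]\le\Lambda e^{-h|x|}$.

\begin{lemm}\label{regular}
The sum of $e^{-h|x|}$ over all $x\in\M$ with $|x|\le r$ which are not $\Lambda$-regular is at most $(r+1)e^h/\Lambda$.
\end{lemm}

\begin{proof}
For an integer $j\ge0$, let $V$ be the set of words with $j\le|x|<j+1$ which are not $\Lambda$-regular. For $x\in V$, both $[xa]$ and $[xb]$ have measure at least $\Lambda e^{-h(j+1)}$. By Lemma~\ref{branch}, at least $\#V$ of these cylinders are pairwise disjoint. Hence $\#V\le e^{h(j+1)}/\Lambda$, and $V$ contributes at most $e^h/\Lambda$.
\end{proof}

\subsection{Averages along words}

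\begin{prop}\label{key}
If $\mu$ is supported in $\M$, then
\[
\limsup_{r\to\infty}\ \sup_{\varphi\in\mathcal F(\mu,\varepsilon)}\ \frac1r\sum_{x\in\M,\ |x|\le r}e^{-h|x|}\varphi(x)\le3(h+1)e^{h\ell}\varepsilon.
\]
\end{prop}

The proof counts the steps along a word at which the measure drops by a definite factor, as in the heavy path decomposition of Sleator and Tarjan \cite{SlT}. It ends with a density point argument related to Jaworski's strong approximate transitivity \cite{Jaw}.

\begin{proof}
Let $M$ be the upper limit in the statement. Choose $r_n\to\infty$ and $\varphi_n\in\mathcal F(\mu,\varepsilon)$ along which the averages tend to $M$. Fix $\Lambda>0$, and call a word regular if it is $\Lambda$-regular. Define functions on $\overline\M$ by
\[
f_n=\frac1{r_n}\sum_{x\text{ regular},\ |x|\le r_n}\varphi_n(x)\,\mathbf 1_{[x^*]}.
\]
Suppose that $j$ words $x$ contribute to $f_n(\xi)$. They are prefixes of $\xi$, and so are the words $x^*$. By \eqref{eq:shadow} and \eqref{eq:light}, the last of them satisfies $e^{-hr_n}\le\nu[x]\le2^{1-j}$. So the $f_n$ are uniformly bounded. After passing to a subsequence, they converge weak-$*$ to some $f\in L^\infty(\nu)$. Lemma~\ref{regular} and \eqref{eq:light} give
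\begin{equation}\label{eq:M}
M\le\frac{e^h}\Lambda+e^{h\ell}\int f\,d\nu.
\end{equation}
As $\Lambda$ is arbitrary, it suffices to prove that $f\le3(h+1)\varepsilon$ almost everywhere.

\paragraph{Step 1: a set of times independent of the prefix.}
For an infinite word $\xi$, let
\[
J_n(\xi)=\Bigl\{k\ge0:\ \nu[\xi_{k+1}]\le\tfrac23\nu[\xi_k]\ \text{ and }\ \nu[\xi_k]\ge e^{-(h+1)r_n}\Bigr\}.
\]
For a finite word, let $J_n(\xi)=\emptyset$. Since $\ln(3/2)>1/3$, we have $\#J_n(\xi)\le1+3(h+1)r_n$. We claim that for every $u\in\M$ and $\nu$-almost every $\xi$,
\begin{equation}\label{eq:times}
f_n(u\xi)\le\frac1{r_n}\sum_{k\in J_n(\xi)}\varphi_n(u\xi_k)+o(1)\quad\text{as }n\to\infty.
\end{equation}

This is clear if $\xi$ is finite, as $u\xi$ then has finitely many prefixes. Otherwise, by Lemma~\ref{martingale}(1), we may assume that $\lambda_k=\nu[\xi_k]/\nu[u\xi_k]$ tends to some $\lambda\in(0,\infty)$. Choose $k_0$ such that $\lambda_{k+1}\le\frac43\lambda_k$ and $\lambda_k\ge\lambda/2$ for all $k\ge k_0$. Suppose that $x=u\xi_k$, with $k\ge k_0$, contributes to $f_n(u\xi)$. Then $x^*=u\xi_{k+1}$ and $|x|\le r_n$, so that
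\[
\nu[\xi_{k+1}]=\lambda_{k+1}\nu[x^*]\le\tfrac23\lambda_k\nu[x]=\tfrac23\nu[\xi_k]
\qquad\text{and}\qquad
\nu[\xi_k]\ge\tfrac\lambda2e^{-hr_n}.
\]
Thus $k\in J_n(\xi)$ as soon as $e^{-r_n}\le\lambda/2$. The finitely many other prefixes of $u\xi$ contribute $O(1/r_n)$. This proves \eqref{eq:times}.

\paragraph{Step 2: averaging over $\mu$.}
Let $y\in\M$. Apply \eqref{eq:times} with $u=yw$ and average over $w$. The set $J_n(\xi)$ does not depend on $w$, and $\varphi_n\in\mathcal F(\mu,\varepsilon)$. Hence, for almost every $\xi$,
\[
\limsup_{n\to\infty}\sum_w\mu(w)f_n(yw\xi)\le3(h+1)\varepsilon.
\]
We integrate in $\xi$, using Fatou's lemma for uniformly bounded functions. Each measure $(yw)_*\nu$ has a bounded density with respect to $\nu$, so weak-$*$ convergence gives
\begin{equation}\label{eq:average}
\sum_w\mu(w)\int f\,d(yw)_*\nu\le3(h+1)\varepsilon\quad\text{for all }y\in\M.
\end{equation}

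\paragraph{Step 3: density points.}
Let $\Omega$ be the set of words that lie in $[x^*]$ for infinitely many regular $x$. Outside $\Omega$ the functions $f_n$ tend to $0$ pointwise, so $f=0$ almost everywhere there.

Let $\xi\in\Omega$ satisfy Lemma~\ref{martingale}(2). It has infinitely many prefixes of the form $y=x^*$ with $x$ regular. Each of them satisfies $e^{h|y|}\nu[y]\le\Lambda e^{h\ell}$. By \eqref{eq:shadow}, for every $w\in\M$,
\[
\int|f-f(\xi)|\,d(yw)_*\nu\le\frac{\Lambda e^{h(\ell+|w|)}}{\nu[y]}\int_{[y]}|f-f(\xi)|\,d\nu.
\]
For fixed $w$, the right-hand side tends to $0$ along these prefixes. Since $\mu$ has finite support, \eqref{eq:average} yields $f(\xi)\le3(h+1)\varepsilon$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{mean}]
Recall that $\Gamma=F\M F$. Choose $g_1,g_2\in F$ with $\mu(g_1\M g_2)\ge(\#F)^{-2}$, and put $\mu'(w)=\mu(g_1wg_2)/\mu(g_1\M g_2)$ for $w\in\M$. Then $\mu'$ is a probability measure on $\M$, and
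\[
\mathcal F(\mu,\varepsilon)\subset\mathcal F\bigl(\mu',(\#F)^2\varepsilon\bigr).
\]
Let $\ell_F=\max_{g\in F}|g|$. For $\varphi\in\mathcal F(\mu,\varepsilon)$ we have
\[
T_\varphi(r):=\sum_{|\gamma|\le r}e^{-h|\gamma|}\varphi(\gamma)
\le e^{2h\ell_F}\sum_{g,g'\in F}\ \sum_{x\in\M,\ |x|\le r+2\ell_F}e^{-h|x|}\varphi(gxg').
\]
The class $\mathcal F(\mu,\varepsilon)$ is invariant under left and right translations. Proposition~\ref{key}, applied to $\mu'$, therefore gives $\limsup_r\sup_\varphi T_\varphi(r)/r\le C\varepsilon$, with $C=3(h+1)(\#F)^4e^{h(\ell+2\ell_F)}$. The theorem now follows from the identity
\[
(s-h)\sum_{\gamma\in\Gamma}e^{-s|\gamma|}\varphi(\gamma)=(s-h)^2\int_0^\infty e^{-(s-h)r}\,T_\varphi(r)\,dr.\qedhere
\]
\end{proof}

\section{Applications to group theory}\label{sec:groups}

\subsection{Amenability}

The group $\Gamma$ is still acylindrically hyperbolic.

\paragraph{Amenable actions have large stabilizers.}
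In the next statement $h_\Gamma$ may be infinite.

\begin{prop}\label{folner}
If the action of $\Gamma$ on $Q$ is amenable, then $\sup_{q\in Q}h_{\Stab(q)}=h_\Gamma$.
\end{prop}

We play ping-pong in the rooted tree $\Y$, with the non-empty set
\[
\mathcal O=\{Y\in\Y\setminus\{L\}:z\in\pi_L(Y)\}.
\]

\begin{lemm}\label{pingpong}
Let $c\in\mathcal C$. The sets $ct^k\mathcal O$, for $k\ne0$, are pairwise disjoint branches at $cL$, and they are contained in $\mathcal O$.
\end{lemm}

\begin{proof}
An axis $Y\ne cL$ belongs to $ct^k\mathcal O$ if and only if $ct^kz\in\pi_{cL}(Y)$. Disjointness follows from (P0) and \eqref{eq:t}. Since $cz\in\pi_{cL}(L)$, the axis $cL$ separates $L$ from any such $Y$. So $Y$ is a strict descendant of $cL$, and $\pi_L(Y)=\pi_L(cL)$ contains $z$. Finally, by Lemma~\ref{paths}(1), the projection to $cL$ of a strict descendant depends only on the child of $cL$ from which it descends. Hence $ct^k\mathcal O$ is a branch.
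\end{proof}

\begin{proof}[Proof of Proposition~\ref{folner}]
Let $\mathcal C_r=\{c\in\mathcal C:|c|\le r\}$, with $r$ so large that $n=\#\mathcal C_r$ is positive. Let $I=\{1,\dots,12\}$. We view each $(q,i,c,j)\in Q\times I\times\mathcal C_r\times I$ as an arrow from $q$ to $q'=qt^{-i}ct^j$. Its reverse is the arrow $(q',j,c^{-1},i)$. Every point is the origin of $144n$ arrows.

By F\o lner's criterion, there is a finite non-empty set $\Phi\subset Q$ with at least $72n\,\#\Phi$ \emph{internal} arrows, that is, arrows with both ends in $\Phi$. Choose such a set of minimal cardinality. Then every $q\in\Phi$ is the origin of at least $36n$ internal arrows. Indeed, removing $q$ would otherwise destroy fewer than $72n$ internal arrows, and leave a smaller set, necessarily non-empty, with the same property.

Call $(q,i)\in\Phi\times I$ \emph{open} if at least $n$ internal arrows begin with $(q,i)$. No pair begins more than $12n$ arrows, and $2\cdot12n+10n<36n$. So every $q\in\Phi$ belongs to at least three open pairs. Let
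\[
P=\{qt^{-i}:(q,i)\text{ is open}\},
\]
which is a finite non-empty subset of $Q$.

Let $p=qt^{-i}$ with $(q,i)$ open. If $c$ and $ce$ are both centred, with $e\in E$, then $z$ and $ez$ lie in $\pi_L(c^{-1}L)$, so $e\in E_0$. We can therefore select at least $n'=n/(12\#E_0)$ internal arrows $(q,i,c,j)$ whose axes $cL$ are distinct. For each of them, with endpoint $q'$, choose two indices $i'\ne j$ such that $(q',i')$ is open. The two elements $g=ct^{j-i'}$ satisfy
\[
pg=q't^{-i'}\in P\quad\text{and}\quad|g|\le r+12|t|.
\]
By Lemmas~\ref{pingpong} and~\ref{branch}, there is a set $G_p$ of at least $n'$ such elements for which the sets $g\mathcal O$ are pairwise disjoint subsets of $\mathcal O$.

Fix $p\in P$. Consider the sequences $g_1,\dots,g_k$ in which each $g_l$ belongs to $G_{pg_1\cdots g_{l-1}}$. There are at least $(n')^k$ of them. Their products are distinct, since they send $\mathcal O$ to disjoint sets. These products have length at most $k(r+12|t|)$. They all lie in $\{g:pg\in P\}$, which is a finite union of cosets of $\Stab(p)$. Letting $k\to\infty$, we get
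\[
h_{\Stab(p)}\ge\frac{\ln\#\mathcal C_r-\ln(12\#E_0)}{r+12|t|}.
\]
By Lemma~\ref{centred}, the upper limit of the right-hand side as $r\to\infty$ is $h_\Gamma$.
\end{proof}

\paragraph{The equality case.}
Take $Q=\Gamma'\backslash\Gamma$. All stabilizers are conjugate to $\Gamma'$ and have exponent $h_{\Gamma'}$. So Proposition~\ref{folner} proves Theorem~\ref{main}(1).

\begin{proof}[Proof of Theorem~\ref{dichotomy}]
Co-amenability is sufficient, as we have just seen. The other condition is sufficient because $h^\infty_{\Gamma',\Gamma}\le h_{\Gamma'}\le h_\Gamma$.

Conversely, suppose that $h_{\Gamma'}=h_\Gamma$ and that $\Gamma'$ is not co-amenable. By Corollary~\ref{small} and Proposition~\ref{recurrent}, the set $\Gamma'\setminus\Esc(R,\alpha)$ has exponent less than $h_\Gamma$, for all $R,\alpha>0$. Its complement in $\Gamma'$ must then have exponent $h_\Gamma$. Hence $h^\infty_{\Gamma',\Gamma}=h_\Gamma$.
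\end{proof}

Theorem~\ref{main}(2) is the transitive case of the next statement.

\begin{theo}\label{sets}
Assume that the action on $X$ is strongly positively recurrent. An action of $\Gamma$ on a non-empty set $Q$ is amenable if and only if $\sup_{q\in Q}h_{\Stab(q)}=h_\Gamma$.
\end{theo}

\begin{proof}
One implication is Proposition~\ref{folner}. For the other, let $K$ be a non-empty compact set with $h_{\Gamma_K}<h_\Gamma$. The statement does not depend on the base point, so we take $o\in K$. By Proposition~\ref{escape}, $h_\Gamma$ is finite and $h_{\Esc(R,\alpha)}<h_\Gamma$ for some $R,\alpha>0$. If the action on $Q$ is not amenable, Corollary~\ref{small} and Proposition~\ref{recurrent} give
\[
\sup_qh_{\Stab(q)}\le\max\Bigl\{h_{\Esc(R,\alpha)},\ \sup_qh_{\Stab(q)\setminus\Esc(R,\alpha)}\Bigr\}<h_\Gamma.\qedhere
\]
\end{proof}

\subsection{Rigidity and growth gap}

\begin{proof}[Proof of Theorem~\ref{gap}]
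Suppose that there are infinite index subgroups $\Gamma_n$ with $h_{\Gamma_n}\to h_\Gamma$. The disjoint union of the sets $\Gamma_n\backslash\Gamma$ is countable and has no finite orbit. The action on it is amenable by Theorem~\ref{sets}, so (FM) fails.

Conversely, in an amenable action without finite orbits all stabilizers have infinite index. By Proposition~\ref{folner}, the supremum of their exponents is $h_\Gamma$.
\end{proof}

\subsection{Counterexamples}

\paragraph{Without acylindrical hyperbolicity.}
Neither part of Theorem~\ref{main} holds for all finitely generated groups. The first fails for the trivial subgroup of an amenable group of exponential growth. The second fails for $F_2\times\{1\}$ in $F_2\times F_2$, with the standard generators.

\paragraph{Strong positive recurrence is not necessary.}
Examples in \cite{CDST} show that the criterion can fail without a growth gap at infinity, so the second alternative of Theorem~\ref{dichotomy} does occur. One might guess that the criterion always fails in that situation. This is false, even when $X$ is hyperbolic.

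\begin{prop}
There is a non-elementary proper action of a group $\Gamma$ on a proper hyperbolic geodesic space which is not strongly positively recurrent, and for which $h_{\Gamma'}=h_\Gamma$ holds exactly when $\Gamma'$ is co-amenable.
\end{prop}

\begin{proof}
Ollivier and Wise \cite{OW} construct a hyperbolic group $G$ with an infinite normal subgroup $\Gamma$ such that $\Gamma$ has Property (T) and $G/\Gamma\cong\mathbb Z$. Let $X$ be a Cayley graph of $G$. Both groups are non-elementary, and Theorem~\ref{main} gives $h_\Gamma=h_G$.

Let $\Gamma'<\Gamma$ satisfy $h_{\Gamma'}=h_\Gamma$. Then $\Gamma'$ is co-amenable in $G$. By Property (T), $\Gamma$ has a finite orbit in $\Gamma'\backslash G$. Since $\Gamma$ is normal, $\Gamma'$ has finite index in $\Gamma$, and so it is co-amenable in $\Gamma$. The reverse implication is Theorem~\ref{main}(1).

Now apply Theorem~\ref{mean} to $G$. If $\mu$ is uniform on $k$ elements with distinct images in $\mathbb Z$, then $\mathbf 1_\Gamma\in\mathcal F(\mu,1/k)$. Hence $(s-h_\Gamma)\mathcal P_\Gamma(s)\to0$. Proposition~\ref{recurrent}, applied to the action of $\Gamma$ on a single point, gives $h^\infty_{\Gamma,\Gamma}=h_\Gamma$ for every choice of base point. By Proposition~\ref{escape}, the action of $\Gamma$ is not strongly positively recurrent.
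\end{proof}

\section{Comments and questions}

\paragraph{Size of the gap.}
Proposition~\ref{key} is proved by compactness, so we obtain no explicit lower bound for $h_\Gamma-h_{\Gamma'}$. For a free group with a free basis, Grigorchuk's formula shows that this difference is comparable to the spectral gap of the simple random walk on $\Gamma'\backslash\Gamma$. We do not know whether the same holds for every word metric on an acylindrically hyperbolic group.

\paragraph{Other groups.}
The proofs of Theorem~\ref{main}(2) and Theorem~\ref{pure} use acylindrical hyperbolicity only through Theorem~\ref{monoid}. They apply to any group covered by finitely many two-sided translates of a free submonoid of rank at least two. Is every such group acylindrically hyperbolic?

\begin{thebibliography}{99}\small

\bibitem{AC} Y.~Antol\'in and L.~Ciobanu, \emph{Formal conjugacy growth in acylindrically hyperbolic groups}, Int. Math. Res. Not. (2017).

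\bibitem{ACT} G.~Arzhantseva, C.~Cashen and J.~Tao, \emph{Growth tight actions}, Pacific J. Math. 278 (2015).

\bibitem{BBF} M.~Bestvina, K.~Bromberg and K.~Fujiwara, \emph{Constructing group actions on quasi-trees and applications to mapping class groups}, Publ. Math. IH\'ES 122 (2015).

\bibitem{BBFS} M.~Bestvina, K.~Bromberg, K.~Fujiwara and A.~Sisto, \emph{Acylindrical actions on projection complexes}, Enseign. Math. 65 (2019); arXiv:1711.08722.

\bibitem{Bro} R.~Brooks, \emph{The bottom of the spectrum of a Riemannian covering}, J. Reine Angew. Math. 357 (1985).

\bibitem{Coh} J.~M.~Cohen, \emph{Cogrowth and amenability of discrete groups}, J. Funct. Anal. 48 (1982).

\bibitem{Cou} R.~Coulon, \emph{Patterson--Sullivan theory for groups with a strongly contracting element}, arXiv:2206.07361.

\bibitem{CDS} R.~Coulon, F.~Dal'Bo and A.~Sambusetti, \emph{Growth gap in hyperbolic groups and amenability}, Geom. Funct. Anal. 28 (2018).

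\bibitem{CDST} R.~Coulon, R.~Dougall, B.~Schapira and S.~Tapie, \emph{Twisted Patterson--Sullivan measures and applications to amenability and coverings}, arXiv:1809.10881.

\bibitem{DGO} F.~Dahmani, V.~Guirardel and D.~Osin, \emph{Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces}, Mem. Amer. Math. Soc. 245 (2017).

\bibitem{DYa} L.~Ding and W.~Yang, \emph{Sublinear projection tracking in acylindrically hyperbolic groups}, arXiv:2607.25555.

\bibitem{DYb} L.~Ding and W.~Yang, \emph{Growth gaps and exponential genericity in acylindrically hyperbolic groups}, arXiv:2607.25578.

\bibitem{DS} R.~Dougall and R.~Sharp, \emph{Amenability, critical exponents of subgroups and growth of closed geodesics}, Math. Ann. 365 (2016).

\bibitem{GM} Y.~Glasner and N.~Monod, \emph{Amenable actions, free products and a fixed point property}, Bull. Lond. Math. Soc. 39 (2007).

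\bibitem{GST} S.~Gou\"ezel, B.~Schapira and S.~Tapie, \emph{Pressure at infinity and strong positive recurrence in negative curvature}, Comment. Math. Helv. 98 (2023).

\bibitem{Gri} R.~I.~Grigorchuk, \emph{Symmetrical random walks on discrete groups}, in Multicomponent random systems, Dekker, 1980.

\bibitem{Jaw} W.~Jaworski, \emph{Strongly approximately transitive group actions, the Choquet--Deny theorem, and polynomial growth}, Pacific J. Math. 165 (1994).

\bibitem{KKN} M.~Kaluba, D.~Kielak and P.~Nowak, \emph{On property (T) for $\mathrm{Aut}(F_n)$ and $\mathrm{SL}_n(\mathbb Z)$}, Ann. of Math. 193 (2021).

\bibitem{OW} Y.~Ollivier and D.~Wise, \emph{Kazhdan groups with infinite outer automorphism group}, Trans. Amer. Math. Soc. 359 (2007).

\bibitem{Osin} D.~Osin, \emph{Acylindrically hyperbolic groups}, Trans. Amer. Math. Soc. 368 (2016).

\bibitem{Rob} T.~Roblin, \emph{Un th\'eor\`eme de Fatou pour les densit\'es conformes avec applications aux rev\^etements galoisiens en courbure n\'egative}, Israel J. Math. 147 (2005).

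\bibitem{ST} B.~Schapira and S.~Tapie, \emph{Regularity of entropy, geodesic currents and entropy at infinity}, Ann. Sci. \'Ec. Norm. Sup\'er. 54 (2021).

\bibitem{SY} A.~Skenderi and G.~Yehuda, \emph{Growth gaps and generating sets}, arXiv:2608.19101.

\bibitem{SlT} D.~Sleator and R.~Tarjan, \emph{A data structure for dynamic trees}, J. Comput. System Sci. 26 (1983).

\bibitem{Sta} M.~Stadlbauer, \emph{An extension of Kesten's criterion for amenability to topological Markov chains}, Adv. Math. 235 (2013).

\bibitem{Yang} W.~Yang, \emph{Statistically convex-cocompact actions of groups with contracting elements}, Int. Math. Res. Not. (2019); arXiv:1612.03648.

\end{thebibliography}
\end{document}
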